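\documentclass[a4paper,11pt,english]{smfart}
\usepackage{amsfonts,amsmath,amssymb,hyperref,smfthm}
\theoremstyle{plain}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\av}{av}
\numberwithin{equation}{section}

\title[Gibbs measures for derivative NLS of arbitrary degree]{Invariant Gibbs measures for periodic derivative nonlinear Schr\"odinger equations of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

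\begin{document}
\frontmatter
\begin{abstract}
We consider on the circle the Hamiltonian equations $i\p_tu+\p_x^2u=iB(u)\p_xu+W(u)$ with polynomial nonlinearities of any degree. We prove that almost every datum of the Gibbs ensemble gives rise to a unique solution, and that the flow preserves the Gibbs measure. The solutions are global when the measure has an $L^p$ density for some $p>1$. The main step is a deterministic uniqueness theorem at the regularity of Brownian motion.
\end{abstract}
\subjclass{35Q55 ; 35A02 ; 37K05 ; 37L50}
\keywords{Derivative Schr\"odinger equation, invariant measure, gauge transform, uniqueness}
\maketitle
\mainmatter

\section{Introduction}

Let $\T=\R/2\pi\Z$, let $A:\C\to\C$ and $V:\C\to\R$ be polynomials in $(z,\ov z)$, and set $B=-\im\p_zA$, $W=\p_{\ov z}V$. This work deals with the Cauchy problem
\begin{equation}\label{eq}
\left\{
\begin{aligned}
&i\p_tu+\p_x^2u=iB(u)\p_xu+W(u),\quad (t,x)\in\R\times\T,\\
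&u(0,x)=u_0(x),
\end{aligned}
\right.
\end{equation}
for data in the Gibbs ensemble. Every real polynomial $B$ comes from some $A$. The main example is the generalised derivative Schr\"odinger equation
\begin{equation}\label{model}
i\p_tu+\p_x^2u=ia|u|^{2\sigma}\p_xu+b|u|^{2k}u,\qquad a,b\in\R,\quad \sigma,k\in\{1,2,\dots\}.
\end{equation}
Thomann and Tzvetkov \cite{TT} built a Gibbs measure for the cubic derivative equation as the first step of a programme: solve the equation on the support of the measure, prove invariance, and deduce global existence and recurrence. We carry out this programme for \eqref{eq}, with no restriction on the degree of $B$.

Integrals over $\T$ are taken with respect to $\dd x/2\pi$. Smooth solutions have two conserved quantities (see the appendix).\\
$\bullet$ The energy
\[
H(u)=\|u\|_{H^1}^2+\cV(u),\qquad \cV(u)=\int_\T\Big(\re\big(\ov{A(u)}\,\p_xu\big)+V(u)-|u|^2\Big).
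\]
$\bullet$ The momentum
\[
P(u)=\im\int_\T\ov u\,\p_xu .
\]

\subsection{Definition of the measure and of the solutions}

Let $(g_n)_{n\in\Z}$ be independent normalised complex Gaussians, and let $\mu$ be the law of
\[
\sum_{n\in\Z}\frac{g_n}{\sqrt{1+n^2}}\,e^{inx}.
\]
This series has the regularity of Brownian motion. Almost surely it is not in $H^{1/2}$, so the product $B(u)\p_xu$ needs a definition.

Fix an even function $\chi\in C_0^\infty(]-2,2[)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. The letters $J,K,M,N$ denote dyadic integers. Set $S_N=\chi(D/N)$, with the convention that $S_r=0$ for $r<1$, and
\[
\Delta_N=S_N-S_{N/2},\quad u_N=\Delta_Nu,\quad u^+=u,\quad u^-=\ov u,\quad \ell_N=\log(2+N).
\]
Let $Q_N(u)$ be the supremum of the following numbers, where $k\in\Z$ and $y\in\T$:
\begin{align}
&N\|u_N\|_{L^\infty}^2,\qquad N^2|\wh{u_N}(k)|^2,\label{Q1}\\
&(N/K)^{\frac12}\,\|S_K(u_M^\pm\,\p_xu_N)\|_{L^\infty},&&K\le N,\ \ N/4\le M\le4N,\label{Q2}\\
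&M^{\frac12}N\,\Big|\int_\T e^{-ikx}u_M^\pm(x)\,u_N(x+y)\Big|,&&M\le N,\ \ k\ne0\text{ for the sign }-.\label{Q3}
\end{align}
We define
\[
[u]=1+\sup_N\frac{Q_N(u)}{\ell_N},\qquad \cE_\Lambda=\{u:[u]\le\Lambda\},\qquad\cE=\bigcup_{\Lambda}\cE_\Lambda .
\]
The set $\cE_\Lambda$ is invariant under translations and conjugation. It is bounded in $C^r(\T)$ for $r<\frac12$, and compact in $C(\T)$. We show in Section \ref{S2} that $\mu(\cE)=1$ and that, for every polynomial $F$, the limit
\[
F(u)\p_xu=\lim_{N\to\infty}F(S_Nu)\,\p_xS_Nu
\]
exists in $H^{-1}$, uniformly on $\cE_\Lambda$. Hence $\cV$, $P$ and the right hand side of \eqref{eq} are well defined and continuous on each $\cE_\Lambda$. The Gibbs measure is the $\sigma$-finite measure
\[
\dd\rho(u)=e^{-\cV(u)}\dd\mu(u).
\]

\begin{defi}
A solution of \eqref{eq} on an interval $I$ is a function $u\in C(I\times\T)$ such that $[u(t)]$ is bounded on compact subsets of $I$, the equation holds in the sense of distributions, and $P(u(t))$ is constant.
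\end{defi}

\subsection{Statement of the main result}

\begin{theo}\label{thm}
Let $A$ and $V$ be arbitrary polynomials as above.
\begin{enumerate}
\item[(i)] Two solutions on an interval which agree at one time are equal. Thus each $u_0\in\cE$ has a unique maximal solution $\Phi(t)u_0$, defined on an interval $I(u_0)$ which may be reduced to $\{0\}$.
\item[(ii)] For $\mu$ almost every $u_0$, the interval $I(u_0)$ is open, and $\cV(\Phi(t)u_0)$ is unbounded near any finite endpoint.
\item[(iii)] The measure $\rho$ is invariant: for every $t\in\R$ and every Borel subset $\mathcal A$ of $D_t=\{u_0:t\in I(u_0)\}$, we have $\rho(\Phi(t)\mathcal A)=\rho(\mathcal A)$.
\item[(iv)] If $e^{-\cV}\in L^p(\dd\mu)$ for some $p>1$, then for $\mu$ almost every $u_0$,
\[
I(u_0)=\R\qquad\text{and}\qquad[\Phi(t)u_0]\le C_{u_0}\log(2+|t|).
\]
This is the case if $V(z)\ge c|z|^q-C$ with $c>0$ and $q>2\max(1,\deg A)$.
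\end{enumerate}
\end{theo}

Equation \eqref{model} corresponds to $A=-\frac{ia}{\sigma+1}|z|^{2\sigma}z$ and $V=\frac b{k+1}|z|^{2k+2}$. With the Poincar\'e recurrence theorem we obtain the following.

\begin{coro}
For all $\sigma,k,a,b$, equation \eqref{model} has a unique local solution for $\mu$ almost every datum. If $b>0$ and $k>2\sigma$, then $\rho$ is finite and invariant, and almost every solution is global and recurrent in $C(\T)$.
\end{coro}

\begin{rema}\label{rem}
There is no smallness assumption, and the equation is not renormalised. If $H$ is invariant under $u\mapsto e^{i\varphi}u$, then the $L^2$ norm is conserved, and (iv) holds on any ball of $L^2$ on which $e^{-\cV}$ is in $L^p(\dd\mu)$. For $b=0$ and $\sigma\ge2$ our result is only local in time. In that case numerical simulations on the line indicate blow-up \cite{LSS}.
\end{rema}

The use of invariant measures to construct global solutions goes back to Bourgain \cite{B}. For $\sigma=1$ and $b=0$, equation \eqref{model} is gauge equivalent to the integrable equation of \cite{TT}. For that equation, invariance and almost sure global existence at small mass were proved by Nahmod, Oh, Rey-Bellet and Staffilani \cite{NORS} (see also \cite{NRSS}), using the local theory of Gr\"unrock and Herr \cite{GH}. The deterministic theory of the cubic equation has since gone much further \cite{DNY,KNV,BP}. For $\sigma\ge2$, the uniqueness results on the circle that we know in the literature come from energy methods and require more than $\frac32$ derivatives, see \cite{AS,HOV}. This is one derivative above the support of $\mu$. To our knowledge, Theorem \ref{thm} is the first construction of a Gibbs flow for a Schr\"odinger equation whose derivative term has degree larger than three. For the generalised KdV equations, all degrees were treated by Chapouto and Kishimoto \cite{CK}.

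The obstacle in higher degree is the following. The gauge transform of Hayashi and Ozawa \cite{HO}, adapted to the circle by Herr \cite{H}, replaces $B(u)\p_xu$ by a potential which contains
\[
\p_x^{-1}\im\big(\p_z^2B(u)\,(\p_xu)^2\big).
\]
This term vanishes for $B=|z|^2$. In general it involves the square of a white noise, and it makes the frequencies $\pm N^{1/2}$ resonate with the frequency $N$. We therefore do not use a fixed point argument. We estimate the difference of two solutions by an energy method, in which this potential drops out because it is real. What remains is the difference of the two potentials, tested against a product of two waves. The key step (Section \ref{S4}) is to control this term by two bilinear estimates, one at each of the two scales. The critical terms cost exactly one logarithm, and we conclude as in Yudovich's theorem \cite{Y}.

Several tools are borrowed. We combine a frequency dependent gauge with a normal form \cite{Sh}, following the work of Tao \cite{Tao} and of Ifrim and Tataru \cite{IT} on the Benjamin--Ono equation. Defining the product through bounds on quadratic expressions is the point of view of rough paths and paracontrolled calculus \cite{Ha,GIP}. Existence is obtained by compactness, in the spirit of Burq, Thomann and Tzvetkov \cite{BTT}, and integrability by a variational bound, in the spirit of \cite{BG}.

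\subsection{Notations and plan of the paper}

\begin{enonce*}[remark]{Notations}
We write $a\lesssim b$ if $a\le Cb$, $a\sim b$ if $a\lesssim b\lesssim a$, and $a\ll b$ if $a\le cb$ for a sufficiently small $c$. The letter $F$ denotes a polynomial in $(z,\ov z)$, with $F_+=\p_zF$ and $F_-=\p_{\ov z}F$. The spectrum of a function is the support of its Fourier coefficients in $x$, and its Wiener norm is their $\ell^1$ norm. We set
\[
\cL=\p_t-i\p_x^2,\qquad\wt\Delta_N=S_{4N}-S_{N/8},\qquad\eps_N=(\ell_N/N)^{\frac12},\qquad\Pi f=f-\int_\T f,
\]
and $\p_x^{-1}f$ is the primitive of $\Pi f$ with mean zero. The norm of $L^p([0,T]\times\T)$ is written $\|\cdot\|_p$. An \emph{average} $\av(f_1\cdots f_r)$ is an expression
\[
\int f_1(\cdot+y_1)\cdots f_r(\cdot+y_r)\,\dd\nu(y),
\]
where $\nu$ is a complex measure of total variation $\lesssim1$, independent of $t$ and of the $f_j$.
\end{enonce*}

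Section \ref{S2} contains the Gaussian estimates and two lemmas on $\cL$. Sections \ref{S3} to \ref{S5} are deterministic and prove uniqueness. The proof of Theorem \ref{thm} is completed in Section \ref{S6}. The appendix describes the truncated flows.

\section{Preliminaries: stochastic and multilinear estimates}\label{S2}

\subsection{The product $F(u)\p_xu$}

Let $u\in\cE$. In this subsection the implicit constants are bounded by $C[u]^C$. By \eqref{Q1},
\[
\|u_N\|_{L^\infty}+\|F(u)-F(S_Nu)\|_{L^\infty}+N^{-1}\|\p_xS_Nu\|_{L^\infty}\lesssim\eps_N .
\]
For $J'\lesssim J$ we set
\begin{equation}\label{pq}
d_JF=F(S_Ju)-F(S_{J/2}u),\quad p_J=(d_JF)\,\p_xS_{J'}u,\quad q_J^\pm=u_J^\pm\,\p_xS_{J'}u .
\end{equation}
These functions have spectrum in $|n|\lesssim J$.

\begin{lemm}\label{product}
We have
\begin{align}
\|S_Kq_J^\pm\|_{L^\infty}&\lesssim\min(1,K/J)^{\frac12}\ell_J,\label{qinf}\\
\|S_Kp_J\|_{L^\infty}&\lesssim(K/J)^{\frac12}\ell_J+J^{-\frac13}.\label{pinf}
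\end{align}
The series $F(u)\p_xu:=F(0)\p_xu+\sum_J(d_JF)\p_xu$ converges in the sense of distributions, and
\begin{gather}
\|S_K(F(u)\p_xu)\|_{L^\infty}+\|S_K(F(S_Nu)\p_xS_Nu)\|_{L^\infty}\lesssim K^{\frac23},\label{prod1}\\
\|S_K(F(u)\p_xu-F(S_Nu)\p_xS_Nu)\|_{L^\infty}\lesssim K^{\frac12}N^{-\frac13}\quad\text{if }K\ll N.\label{prod2}
\end{gather}
\end{lemm}

\begin{proof}
If $K>J/16$, then \eqref{qinf} follows from \eqref{Q1}. Otherwise only the $\p_xu_M$ with $J/4\le M\le4J$ contribute, and we use \eqref{Q2}.

By Taylor's formula, $p_J=\sum_\pm F_\pm(u)q_J^\pm$ up to an error of size $J\eps_J^3$. Write $F_\pm(u)=F_\pm(S_Ku)+\sum_{M>K}d_MF_\pm$. After applying $S_K$, the first term sees only $S_{CK}q_J^\pm$, and the term of index $M$ sees only $S_{CM}q_J^\pm$. Since $\sum_M\eps_M\min(1,M/J)^{1/2}\ell_J\lesssim J^{-1/3}$, we get \eqref{pinf}.

For $J\ge K$ we have $S_K((d_JF)\p_xu)=S_Kp_J$ with $J'=CJ$. This gives the convergence of the series and the bound on the first term in \eqref{prod1}. The function in \eqref{prod2} equals
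\[
\sum_{J>N}S_K\big((d_JF)\p_xu\big)+\sum_{J\le N}S_K\big((d_JF)\p_x(1-S_N)u\big).
\]
In the second sum only $J\sim N$ contributes, and each term is the difference of two terms $S_Kp_J$. So \eqref{prod2} follows from \eqref{pinf}. It implies the rest of \eqref{prod1} for $K\ll N$. For $N\lesssim K$ the bound $N\eps_N$ suffices.
\end{proof}

\subsection{Large deviation bounds}

\begin{lemm}\label{gauss}
There exist $c,C>0$ such that $\int e^{cQ_N}\dd\mu\le CN^C$ for all $N$. In particular $[u]\in L^r(\dd\mu)$ for every $r<\infty$.
\end{lemm}

\begin{proof}
Fix the parameters in \eqref{Q1}--\eqref{Q3} and replace the $L^\infty$ norms by values at a point. We obtain moduli of polynomials of degree two in the Gaussians, and we claim that they are bounded in $L^2(\dd\mu)$.

This is clear for \eqref{Q1}. The integral in \eqref{Q3} is a sum of $O(M)$ terms $g_m^\pm g_n$ with coefficients $O(M^{-1}N^{-1})$, which are orthogonal up to the exchange of $m$ and $n$. In \eqref{Q2} there are $O(KN)$ terms with coefficients $O(N^{-1})$. There $|g_n|^2$ may be replaced by $|g_n|^2-1$, because its coefficient is odd in $n$. This proves the claim.

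By the Wiener chaos estimate (see e.g. \cite[Section 2]{TT}), the $L^r$ norms of these polynomials are $O(r)$, so they have uniform exponential moments. By Bernstein's inequality, the suprema in $x$ and $y$ may be restricted to $O(N)$ points at the cost of a constant factor. Thus $Q_N$ is controlled by the maximum of $O(N^C)$ such variables.
\end{proof}

\begin{lemm}\label{lyap}
Let $r,C_0<\infty$. There exist non negative functions $\Xi,\Xi'\in L^r(\dd\mu)$ with $[u]\le C\log(2+\Xi(u))$ and with the following property. If a curve $u(t)$ has $C^1$ Fourier coefficients and satisfies $\|S_N\p_tu\|_{L^\infty}\le C_0N^2[u]^{C_0}$ for all $N$ and $t$, then
\[
\Xi(u(t))\le\Xi(u(0))+\Big|\int_0^t\Xi'(u(\tau))\,\dd\tau\Big|.
\]
\end{lemm}

\begin{proof}
The number $Q_N(u)$ is a supremum of moduli of quadratic forms in $S_{8N}u$. Hence $Q_N(u(t))$ is locally Lipschitz, with derivative at most $C_1N^{C_1}[u]^{C_1}$. Take
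\[
\Xi=\sum_NN^{-m}e^{\kappa Q_N},\qquad\Xi'=\kappa C_1[u]^{C_1}\sum_NN^{C_1-m}e^{\kappa Q_N}.
\]
By Lemma \ref{gauss}, both are in $L^r(\dd\mu)$ if $\kappa$ is small and $m$ is large. Finally $\kappa Q_N\le\log\Xi+m\log N$.
\end{proof}

\subsection{A bilinear estimate and a normal form}

Here all functions are $C^1$ in $t\in[0,T]$ and smooth in $x$. The constants do not depend on $T$.

\begin{lemm}\label{bil}
Let $\lambda>0$, assume that $g|_{t=0}=0$, and set
\[
\mathfrak n=\sup_{t,n}\big(|\wh f(t,n)|+\lambda^{-1}|\wh{\cL f}(t,n)|\big)\,\big(\|g\|_2+\lambda^{-1}\|\cL g\|_2\big).
\]
For $k\neq0$ we have $\|\wh{f\ov g}(k)\|_{L^2(0,T)}\lesssim(1+\lambda/|k|)^{1/2}\,\mathfrak n$. If $f$ has spectrum in $|n|\ge m$ with $m\ge\max(1,|k|)$, then $\|\wh{fg}(k)\|_{L^2(0,T)}\lesssim(1+\lambda/m)^{1/2}\,\mathfrak n$.
\end{lemm}

\begin{proof}
Write $\wh f(t,n)=e^{-in^2t}f_n(t)$, and likewise for $g$. The function to be estimated has the form $\sum_ne^{-i\omega_nt}c_n(t)$, where
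\[
c_n(0)=0,\qquad\sum_n\big(\|c_n\|_{L^2}^2+\lambda^{-2}\|\p_tc_n\|_{L^2}^2\big)\lesssim\mathfrak n^2.
\]
Extend $c_n$ by reflection about $T$, and then by zero. The Cauchy--Schwarz inequality on the Fourier side in time gives
\[
\Big\|\sum_ne^{-i\omega_nt}c_n\Big\|_{L^2}^2\lesssim\mathfrak n^2\sup_{\tau\in\R}\sum_n\frac1{1+\lambda^{-2}(\tau-\omega_n)^2}.
\]
In the first case the numbers $\omega_n=2nk+k^2$ are $2|k|$ separated. In the second case the numbers $\omega_n=n^2+(k-n)^2$ are $2m$ separated on each of the sets $\pm n\ge m$.
\end{proof}

\begin{lemm}\label{nf}
Let $N\ge8$, and let $f_j$ have spectrum in $N_j/2\le|n|\le2N_j$. Denote by $N_+$ and $N_-$ the largest and the smallest of $N,N_1,N_2$. If $g$ has spectrum in $|n|\ll N_-$, then for any choice of the two signs,
\[
\wt\Delta_N(gf_1^\pm f_2^\pm)=\cL\cT(g,f_1,f_2)-\cT(\p_tg,f_1,f_2)-\cT(g,\cL f_1,f_2)-\cT(g,f_1,\cL f_2),
\]
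where $\cT(g,f_1,f_2)=(N_+N_-)^{-1}\av(g\cdot f_1^\pm\cdot f_2^\pm)$ has spectrum in $|n|\le8N$.

Similarly, if $g$ has spectrum in $K/2\le|n|\le2K$ with $K\ll N$, then
\[
\wt\Delta_N(gf^\pm)=\cL\cT(g,f)-\cT(\p_tg,f)-\cT(g,\cL f),
\]
where $\cT(g,f)=(NK)^{-1}\av(g\cdot f^\pm)$ has spectrum in $|n|\le8N$.
\end{lemm}

\begin{proof}
Let $\eta,\xi_1,\xi_2$ be the frequencies of $g,f_1^\pm,f_2^\pm$. Set $n=\eta+\xi_1+\xi_2$ and $\Omega=n^2\mp\xi_1^2\mp\xi_2^2$. The identity holds if the symbol of $\cT$ is that of $\wt\Delta_N$ divided by $i\Omega$, multiplied by smooth cut-offs equal to $1$ on the spectra.

Up to $O(|\eta|N_+)$, the function $\Omega$ is one of
\[
2\xi_1\xi_2,\qquad 2n\xi_1,\qquad 2n\xi_2,\qquad n^2+\xi_1^2+\xi_2^2 .
\]
We may assume that the two largest of $N,N_1,N_2$ are comparable. Take as variables $\eta/N_-$, the lowest of the three frequencies divided by $N_-$, and one of the other two divided by $N_+$. Then $\Omega$ is $N_+N_-$ or $N_+^2$ times a polynomial with bounded coefficients, which stays away from $0$ on the support of the cut-offs. So $N_+N_-$ times the symbol lies in a bounded subset of $C_0^\infty(\R^3)$, and it is the Fourier transform of a measure of bounded total variation.

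The second statement is proved in the same way, with $\Omega=n^2\mp(n-\eta)^2$ and the variables $\eta/K$, $n/N$.
\end{proof}

\section{Study of the equation at frequency $N$}\label{S3}

If $u$ is a solution of \eqref{eq}, then $u\big(t,x-\int_0^t\int_\T B(u)\big)$ solves
\begin{equation}\label{eq2}
\cL u=\big(\Pi B(u)\big)\p_xu-iW(u).
\end{equation}
This transformation is invertible and preserves $[u(t)]$ and $P$. It is therefore enough to prove uniqueness for \eqref{eq2}.

In Sections \ref{S3} to \ref{S5}, $u$ and $u'$ are two solutions of \eqref{eq2} on $[0,T]$, $T\le1$, with values in $\cE_\Lambda$ and with $u(0)=u'(0)$. Constants may depend on $\Lambda$ but not on $T$. For an expression $h(u)$ we write $\delta h=h(u)-h(u')$, and we set $w=\delta u$. Note that $\delta P=0$.

Fix a dyadic number $c_0\le\frac1{64}$ so small that $b_N=\Pi B(S_{c_0N}u)$ has spectrum in $|n|\le N/32$. We define
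\[
\theta_N=\tfrac12\p_x^{-1}b_N,\qquad v_N=e^{-i\theta_N}u_N,\qquad R_N=\cL u_N-b_N\p_xu_N-\tfrac12(\p_xb_N)u_N .
\]
For any $f$ and any real $\theta$,
\begin{equation}\label{conj}
\cL(e^{-i\theta}f)=e^{-i\theta}\big(\cL f-2\p_x\theta\,\p_xf-\p_x^2\theta\,f+i(\p_x\theta)^2f-i\p_t\theta\,f\big),
\end{equation}
and therefore
\begin{equation}\label{eqv}
\cL v_N=i\big((\p_x\theta_N)^2-\p_t\theta_N\big)v_N+e^{-i\theta_N}R_N .
\end{equation}

We fix $s=\frac25$ and $L_N=N^{0.52}$, and we measure the difference by
\begin{gather*}
E=\sup_NN^s\|w_N(T)\|_{L^2},\qquad X=\sup_NN^s\|w_N\|_2,\\
Z=X+\sup_NN^s\big(N^{-1}\|\cL w_N\|_2+N^{-0.51}\|\cL\delta v_N\|_2\big),\qquad Y=(XZ)^{\frac12}.
\end{gather*}
We may assume that $X>0$. We will see that $Z$ is finite, and then that $Z\lesssim X$.

We write $h=O(\alpha,\beta)$ if $\|h(u)\|_\infty+\|h(u')\|_\infty\lesssim\alpha$ and $\|\delta h\|_2\lesssim\beta Y$. Products and their averages obey the rule
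\[
O(\alpha,\beta)\,O(\alpha',\beta')=O(\alpha\alpha',\alpha\beta'+\alpha'\beta).
\]
Set $\cO_N=O(\eps_N,N^{-s})$. From \eqref{Q1}, Taylor's formula and $\eps_N\lesssim N^{-s}$, we get
\begin{equation}\label{rules}
\left\{
\begin{aligned}
&F(u),\ F(S_Nu),\ e^{\pm i\theta_N}=O(1,1),\\
&u_N,\ v_N,\ d_NF,\ F(u)-F(S_Nu),\ \Delta_NF(u)=\cO_N,\\
&\p_x^jS_Nu=N^j\cO_N\quad(j\ge1),\\
&d_JF=\textstyle\sum_\pm F_\pm(u)u_J^\pm+\cO_J^2,\\
&\textstyle\int_\T d_JF=\cO_J^2,\qquad S_Kd_JF=\cO_J^2\quad(K\le J/16).
\end{aligned}
\right.
\end{equation}
For the last line, replace $F_\pm(u)$ by $F_\pm(S_{cJ}u)$ in the line before it; for $J\ge2$ the sum then has spectrum in $|n|\ge J/4$. The bounds \eqref{rules} do not use the equation. They hold with $X$ in place of $Y$, and also at time $T$ with $E$ in place of $Y$.

A term is called \emph{negligible} if it is $O(N^{-1/2}\ell_N^C,\,N^{-s}\ell_N)$. Only one logarithm is allowed in the second entry. For instance $\cO_N$ and $N\cO_N^3$ are negligible, and so is the product of a negligible term by $O(1,1)$.

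\subsection{Decomposition of $R_N$}

Let $\kappa_N$ be the kernel of $\Delta_N$ on $\R$. We have
\begin{equation}\label{comm}
[\Delta_N,\varphi]f(x)=-\int_\R\int_0^1y\,\kappa_N(y)\,\p_x\varphi(x-ry)\,f(x-y)\,\dd r\,\dd y .
\end{equation}
Hence, if $\varphi$ has spectrum in $|n|\le N/8$, then $[\Delta_N,\varphi]\p_xu$ is a sum of averages $\av(\p_x\varphi\cdot u_J)$ with $N/4\le J\le4N$.

\begin{lemm}\label{dec}
Up to a negligible term, $R_N$ is obtained by applying $\wt\Delta_N$ to a bounded number of sums of the forms
\begin{align*}
&\mathrm{(I)}&&\sum_{M\lesssim N}\av\big(F(S_{M'}u)\cdot\p_xu_M^\pm\cdot u_J^\pm\big),&&M'\ll M,\ \ J\sim N,\\
&\mathrm{(II)}&&\sum_{J\lesssim N}\av\big(p_J^\pm\cdot u_M^\pm\big),&&M\sim N,\\
&\mathrm{(III)}&&\sum_{J\gg N}\Delta_N\big(F(S_{cN}u)\,\Pi q_J^\pm\big),\\
&\mathrm{(IV)}&&\sum_{J\gg N}\ \sum_{M>cN}\Delta_N\big((d_MF)\,\Pi q_J^\pm\big).
\end{align*}
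Here $c$ is a small dyadic constant, and $J'\ge4J$ in the definition of $q_J^\pm$.
\end{lemm}

\begin{proof}
We have $R_N=\wt\Delta_NR_N$ and
\begin{multline*}
R_N=[\Delta_N,b_N]\p_xu-\tfrac12(\p_xb_N)u_N+\sum_{J>c_0N}\Delta_N\big((d_JB)\p_xu\big)\\
-\Big(\sum_{J>c_0N}\int_\T d_JB\Big)\p_xu_N-i\Delta_NW(u).
\end{multline*}
The second line is $N\cO_N^3+\cO_N$. In the sum of the first line we may replace $\p_xu$ by $\p_xS_{CJ}u$. By \eqref{rules}, this sum is then $\sum_{J,\pm}\Delta_N(B_\pm(u)q_J^\pm)$, up to the negligible error $\sum_{J>c_0N}J\cO_J^3$.

$\bullet$ The terms with $J\lesssim N$, and the first two terms of $R_N$, are averages of $(F\,\p_xS_{M_0}u^\pm)\cdot u_J^\pm$. Here $M_0\sim J\sim N$, and $F$ is evaluated at $u$ or at $S_{c_0N}u$. With an error $N\cO_N^3$ we may evaluate it at $S_{cM_0}u$. The telescoping identity
\[
F(S_{cM_0}u)\p_xS_{M_0}u=\sum_{M\le M_0}\Big(F(S_{cM/2}u)\p_xu_M+(d_{cM}F)\p_xS_Mu\Big)
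\]
and its conjugate give (I) and (II).

$\bullet$ For the terms with $J>J_0=CN$, we first consider the mean of $q_J^\pm$. By parity $\int_\T q_J^+=0$, while
\[
\sum_{J>J_0}\int_\T q_J^-=iP(u)-\sum_{J\le J_0}\int_\T q_J^-=O\big(1,N^{\frac12-s}\ell_N^{\frac12}\big).
\]
The first entry comes from \eqref{qinf}, and the second one from $\delta P=0$ and $q_J^-=J\cO_J^2$. The product of this sum with $\Delta_NB_-(u)=\cO_N$ is negligible. The remaining terms give (III) and (IV).
\end{proof}

\subsection{Bounds for one solution}

\begin{lemm}\label{one}
For each of the two solutions we have
\[
\|R_N\|_\infty+\|\cL v_N\|_\infty+N^{-\frac12}\|\p_t\theta_N\|_\infty\lesssim\ell_N^C,\qquad\|\cL u_N\|_\infty\lesssim N\eps_N .
\]
Moreover, uniformly in $t$ and $n$, and for $j=0,1$,
\[
|\wh{\cL u_N}(n)|\lesssim\ell_N^C,\qquad|\wh{\p_x^jv_N}(n)|\lesssim N^{j-1}\ell_N^{\frac12},\qquad|\wh{\cL\p_x^jv_N}(n)|\lesssim N^{j-\frac12}\ell_N^C .
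\]
In particular $Z<\infty$.
\end{lemm}

\begin{proof}
By \eqref{Q1}, $F(S_Nu)$ has Wiener norm $\lesssim\ell_N^C$. The function $e^{-i\theta_N}$ is bounded in $H^1$, so its Wiener norm is $\lesssim1$. Since $M^{-1}\p_xu_M=\av(u_M)$, the bound given by \eqref{Q3} extends to derivatives of the two factors.

$\bullet$ By \eqref{rules} and \eqref{qinf}, the sums (II) and (IV) are bounded in $L^\infty$ by $N^{-1/2}\ell_N^C$, and the sums (I) and (III) by $\ell_N$. By \eqref{Q3}, the Fourier coefficients of index $k\ne0$ are $\lesssim M^{1/2}N^{-1}\ell_N$ for the product of the last two factors in (I), and $\lesssim J^{-1/2}\ell_J$ for $q_J^\pm$. In (I) the index $k=0$ is removed by $\wt\Delta_N$ when $N\geq8$. Therefore
\[
\|R_N\|_\infty\lesssim\ell_N^C,\qquad|\wh{R_N}(n)|\lesssim N^{-\frac12}\ell_N^C .
\]
The two bounds on $\cL u_N$ follow from the definition of $R_N$.

$\bullet$ Let $U=S_{c_0N}u$. Since $\p_z\p_{\ov z}B$ is real,
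\[
\p_t\theta_N=\re\Big(i\,\Pi\big(\p_zB(U)\p_xU\big)+\p_x^{-1}\big(\p_zB(U)\cL U-i\p_z^2B(U)(\p_xU)^2\big)\Big).
\]
By \eqref{Q3}, the Fourier coefficients of $(\p_xU)^2$ are $\lesssim N^{1/2}\ell_N$. Hence $\p_t\theta_N$ is the sum of $\re(i\p_zB(U)\p_xU)$ and of a function of Wiener norm $\lesssim N^{1/2}\ell_N^C$. Again by \eqref{Q3}, the Fourier coefficients of $u_N\p_xU^\pm$ are $\lesssim N^{-1/2}\ell_N$. We obtain
\[
\|\p_t\theta_N\|_\infty\lesssim N^{\frac12}\ell_N^C,\qquad|\wh{u_N\p_t\theta_N}(n)|\lesssim N^{-\frac12}\ell_N^C .
\]
With \eqref{eqv}, this gives the bounds on $v_N$ and $\cL v_N$. Both functions have the form $e^{-i\theta_N}f$, where $f$ has spectrum in $|n|\lesssim N$, so a derivative costs a factor $N$.
\end{proof}

\subsection{Bounds for the difference}

\begin{lemm}
Let $M\sim N$. In \eqref{B1} and \eqref{B2}, the first factor may come from either solution. For $K\lesssim N$ and $j=0,1$,
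\begin{equation}\label{B1}
\big\|S_K\Pi\big(\p_x^jv_M\,\ov{\delta v_N}\big)\big\|_2\lesssim(K+L_N)^{\frac12}N^{j-1-s}\ell_N^{\frac12}\,Y .
\end{equation}
For $K\ll N$ and $0\le j,j'\le2$,
\begin{equation}\label{B2}
\big\|S_K\big(\p_x^ju_M\,\p_x^{j'}w_N\big)\big\|_2\lesssim K^{\frac12}N^{j+j'-1-s}\ell_N^C\,Y .
\end{equation}
Finally, if $J'\ge4J$ in \eqref{pq}, then for all $K$,
\begin{equation}\label{B3}
S_K\Pi q_J^\pm=O\Big(\min(1,K/J)^{\frac12}\ell_J,\ \big(\min(K,J)+L_J\big)^{\frac12}J^{-s}\ell_J^{\frac12}\Big).
\end{equation}
\end{lemm}

\begin{proof}
For \eqref{B1}, apply Lemma \ref{bil} with $\lambda=(Z/X)N^{0.51}$. By Lemma \ref{one} and the definition of $Z$, we have $\mathfrak n\lesssim N^{j-1-s}\ell_N^{1/2}X$. It remains to note that
\[
\sum_{0<|k|\le2K}\Big(1+\frac\lambda{|k|}\Big)\lesssim\frac ZX(K+L_N).
\]
For \eqref{B2}, use the second part of Lemma \ref{bil} with $\lambda=(Z/X)N$.

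The first entry of \eqref{B3} is \eqref{qinf}. If $K>J/16$, the second entry follows from $q_J^\pm=J\cO_J^2$. So let $K\le J/16$.

$\bullet$ In $S_Kq_J^-$, only the products $\ov{u_J}\,\p_xu_M$ with $M\sim J$ occur. Since $e^{i(\theta_J-\theta_M)}=1+\cO_J$,
\[
\ov{u_J}\,\p_xu_M=\ov{v_J}\,\p_xv_M+J\cO_J^3+\cO_J^2 .
\]
The last two terms contribute $J^{-s}\ell_J$. To the first one we apply \eqref{B1}, after writing
\[
\delta(\ov{v_J}\,\p_xv_M)=\ov{\delta v_J}\,\p_xv_M+\p_x\big(\ov{v'_J}\,\delta v_M\big)-\ov{\p_xv'_J}\,\delta v_M .
\]

$\bullet$ If $\varphi$ has spectrum in $|n|\le2K$, an integration by parts gives
\[
2\int_\T\varphi\,q_J^+=\int_\T(\wt\Delta_Ju)\big([\Delta_J,\varphi]\p_xu-(\p_x\varphi)u_J\big).
\]
By \eqref{comm} and duality, $S_Kq_J^+=K\cO_J^2$, which implies \eqref{B3}.
\end{proof}

\begin{lemm}\label{diff}
The sums $\mathrm{(IV)}$ are negligible, and
\begin{equation}\label{mod}
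R_N=O(\ell_N^C,N^{\frac12-s}\ell_N^C),\qquad\cL u_N=N\cO_N,\qquad\p_tu_N=N^2\cO_N .
\end{equation}
\end{lemm}

\begin{proof}
In (IV) we may replace $q_J^\pm$ by $S_{CM}q_J^\pm$. The $L^\infty$ bound was seen above. By \eqref{B3}, the second entry is at most
\[
\sum_{M,J\gtrsim N}\Big(M^{-s}\min(1,M/J)^{\frac12}\ell_J+\eps_M\min(M,J)^{\frac12}J^{-s}\ell_J^{\frac12}+\eps_MJ^{0.26-s}\ell_J^{\frac12}\Big).
\]
The first two sums are $\lesssim\sum_{J\gtrsim N}J^{-s}\ell_J\log(2+J/N)\lesssim N^{-s}\ell_N$, and the third one is $\lesssim\eps_N$. So (IV) is negligible.

By \eqref{B3} again, the term of index $J$ in (III) is
\begin{equation}\label{III}
O\Big((N/J)^{\frac12}\ell_J,\ (N+L_J)^{\frac12}J^{-s}\ell_J\Big).
\end{equation}
The terms of (I) are $M\cO_M\cO_N$, and those of (II) are $J\cO_J^2\cO_N$. Summing gives the bound on $R_N$. The two other bounds follow from the definition of $R_N$.
\end{proof}

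\subsection{Reduction of $R_N$ to a negligible term}

\begin{prop}\label{normal}
Let $N$ be large. Let $h$ be either $R_N$, or $\wt\Delta_N$ applied to a sum of the form $\mathrm{(I)}$. Then $h=\cL a_N+r_N$, where $Na_N$ and $r_N$ are negligible, $a_N$ has spectrum in $|n|\le8N$, and
\[
\delta a_N(0)=0,\qquad\|\delta a_N(T)\|_{L^2}\lesssim N^{-1-s}\ell_NE .
\]
\end{prop}

\begin{proof}
By Lemmas \ref{dec} and \ref{diff}, we have to treat (I), (II) and (III). We apply Lemma \ref{nf}, and we estimate the time derivatives by \eqref{mod}. In particular $\p_tF(S_Mu)=M^2\cO_M$. The function $a_N(t)$ will be a polynomial expression in $u(t)$ whose estimate uses only \eqref{rules}. This gives the two assertions at fixed time.

$\bullet$ \emph{The sums $\mathrm{(I)}$.} Here $N_+N_-\sim NM$. The term of index $M$ contributes $\cO_M\cO_N$ to $Na_N$, and
\[
N^{-1}M^2\cO_M^2\cO_N+\cO_M\cO_N
\]
to $r_N$. The sums over $M\lesssim N$ are $\cO_N$ and $N\cO_N^3+\cO_N$.

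$\bullet$ \emph{The sums $\mathrm{(II)}$.} The terms with $J\sim N$ are $N\cO_N^3$. For $J\ll N$, set $\gamma_J=\max(J/N,1/J)^{1/2}$ and choose $K\sim\gamma_JJ$. We have $p_J=J\cO_J^2$ and $\p_tp_J=J^3\cO_J^2$. By \eqref{pinf}, the contribution of $S_Kp_J$ is
\begin{equation}\label{II}
O\big(\gamma_J^{\frac12}\ell_J,\ J^{\frac12-s}\ell_J^{\frac12}\big)\,\cO_N,
\end{equation}
and we put it in $r_N$. To each dyadic piece of $(1-S_K)p_J$ we apply the second part of Lemma \ref{nf}. The contributions to $Na_N$ and $r_N$ are
\[
\Big(\frac1K+\frac{J^2}{NK}\Big)J\cO_J^2\,\cO_N .
\]
The factor in parentheses is $\lesssim\gamma_J$, so these contributions also satisfy \eqref{II}. Since $\sum_J\gamma_J^{1/2}\lesssim1$, the sum of \eqref{II} over $J$ is $O(\ell_N,N^{1/2-s}\ell_N^{1/2})\,\cO_N$, which is negligible.

$\bullet$ \emph{The sums $\mathrm{(III)}$.} By \eqref{III}, the part $J>N^4$ is $O(N^{-3/2}\ell_N,N^{-0.56}\ell_N)$. For $J\le N^4$ we may drop $\Pi$, and keep in $q_J^\pm$ only the $\p_xu_M$ with $M\sim J$. Lemma \ref{nf} applies with $N_+N_-\sim JN$. It gives the contribution $\cO_J^2$ to $Na_N$, and
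\[
N\cO_N\cO_J^2+N^{-1}J\cO_J^2
\]
to $r_N$. The sums over $J$ are $\cO_N^2$ and $N\cO_N^3+O(N^{-1}\ell_N^2,N^{-0.6}\ell_N)$.
\end{proof}

\section{Study of the potential $\p_t\theta_N$}\label{S4}

\subsection{Regularity in time of $b_N$}

\begin{lemm}\label{time}
Let $K\le N$ and $\omega\ge1$. We can write $\Delta_K\p_tb_N=\p_t\alpha+\beta$, with $\delta\alpha(0)=0$, $\|\delta\alpha(T)\|_{L^2}\lesssim\ell_N^CE$ and
\[
\omega\|\delta\alpha\|_2+\|\delta\beta\|_2\lesssim\big(K^{\frac12}\omega^{\frac{1-s}2}+K^{2-s}\big)\ell_N^C\,Y .
\]
If $\omega\ge N^2$, we can take $\alpha=0$.
\end{lemm}

\begin{proof}
In this proof we omit the factor $\ell_N^CY$ from the estimates of differences. Up to a constant, $B(S_{c_0N}u)$ is a linear combination of $O(\ell_N^C)$ products $h=u_{M_1}^\pm\cdots u_{M_r}^\pm$ with $N\ge M=M_1\ge M_2\ge\cdots$. It suffices to treat one of them.

If $M\lesssim K$, then $\p_th=K^2\cO_K$ by \eqref{mod}, and we put $\Delta_K\p_th$ in $\beta$.

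If $M\gg K$, then $\Delta_Kh=0$ unless $M_2\sim M$. Write $h=fg$, where $f$ is the product of the first two factors. Set $m=M_3$, or $m=1$ and $g=1$ if $r=2$, and let $K'=\max(K,m)$. Then
\[
g=\cO_m,\qquad\p_tg=m^2\cO_m,\qquad K'\le Km,\qquad\Delta_Kh=\Delta_K(g\,S_{CK'}f).
\]
We claim that for some $\Omega\le N^2$,
\begin{equation}\label{claim}
\Omega\|\Delta_K\delta h\|_2+\|\Delta_K\p_t\delta h\|_2\lesssim K^{\frac12}\Omega^{\frac{1-s}2}.
\end{equation}
The lemma follows from this claim: we put $\Delta_Kh$ in $\alpha$ if $\Omega>\omega$, and we put $\Delta_K\p_th$ in $\beta$ otherwise.

$\bullet$ Assume that $K'\sim M$, or that the two factors of $f$ have opposite signs. Take $\Omega=K'M$. Since $f=\cO_M^2$,
\[
\|\Delta_K\delta h\|_2\lesssim M^{-\frac12-s}m^{-\frac12}\le K^{\frac12}\Omega^{-\frac12}M^{-s}\le K^{\frac12}\Omega^{-\frac{1+s}2}.
\]
Moreover $S_{CK'}\p_tf=\Omega\,\cO_M^2$. For $K'\sim M$ this follows from \eqref{mod}. For opposite signs we also use the identity
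\begin{equation}\label{cont}
\p_t(f_1\ov{f_2})=i\p_x\big(\p_xf_1\,\ov{f_2}-f_1\,\ov{\p_xf_2}\big)+\cL f_1\,\ov{f_2}+f_1\,\ov{\cL f_2}.
\end{equation}
As $m^2\le\Omega$, we get \eqref{claim}.

$\bullet$ Assume that $K'\ll M$ and that the two signs are equal. Take $\Omega=M^2$. By \eqref{B2},
\[
\|g\,S_{CK'}\delta f\|_2\lesssim m^{-\frac12}K'^{\frac12}M^{-1-s}\le K^{\frac12}M^{-1-s}.
\]
By \eqref{Q3}, the Fourier coefficients of $f(u')$ are $\lesssim M^{-3/2}\ell_M$. The Wiener norm of $\delta g$ is $\lesssim m^{1/2}\|\delta g\|_{L^2}$, so
\[
\|\Delta_K(f(u')\,\delta g)\|_2\lesssim K^{\frac12}M^{-\frac32}m^{\frac12-s}\le K^{\frac12}M^{-1-s}.
\]
This bounds the first term in \eqref{claim}. The same argument applies to $f\p_tg$, with an extra factor $m^2\le\Omega$. Finally, $\p_tf$ is the sum of $M\cO_M^2$ and of two products in which $\p_x^2$ falls on one factor. The term $M\cO_M^2$ contributes $M^{1/2-s}$. The two products are treated like $f$, with an extra factor $M^2$.
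\end{proof}

\begin{coro}\label{close}
We have $\p_t\theta_N=O(N^{\frac12}\ell_N^C,N^{1-s}\ell_N^C)$ and $\cL v_N=O(\ell_N^C,N^{\frac12-s}\ell_N^C)$. Moreover $Z\lesssim X$, and hence $Y\lesssim X$.
\end{coro}

\begin{proof}
The first bound follows from Lemma \ref{one}, and from Lemma \ref{time} with $\omega=N^2$. The second one then follows from \eqref{eqv} and \eqref{mod}. Together with \eqref{mod}, it gives $Z\lesssim Y=(XZ)^{1/2}$, and we know that $Z$ is finite.
\end{proof}

\subsection{The contribution of $\p_t\theta_N$ to the energy estimate}

\begin{prop}\label{key}
For $N$ large we can write $\p_t\theta_N=\zeta_N+\zeta_N^\sharp$, where both functions are real and are $O(N^{\frac12}\ell_N^C,N^{1-s}\ell_N^C)$. The product $\zeta_N^\sharp u_N$ is $\wt\Delta_N$ applied to a bounded number of sums of the form $\mathrm{(I)}$, and
\begin{equation}\label{keyest}
\Big|\int_0^T\!\!\int_\T\delta\zeta_N\,v'_N\,\ov{\delta v_N}\Big|\lesssim N^{-2s}\big(\ell_NX^2+N^{-\frac1{20}}E^2\big).
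\end{equation}
\end{prop}

\begin{proof}
For each $K\le N$ we construct a decomposition
\[
\Delta_K\p_tb_N=\p_t\alpha_K+\beta_K+\beta_K^\sharp,
\]
and we estimate $\mathfrak m_K=NK\|\delta\alpha_K\|_2+\|\delta\beta_K\|_2$.

$\bullet$ If $K\le L_N$, we use Lemma \ref{time} with $\omega=NK$, and we take $\beta_K^\sharp=0$. Thus
\begin{equation}\label{m1}
\mathfrak m_K\lesssim\big(K^{0.8}N^{0.3}+K^{1.6}\big)\ell_N^CX .
\end{equation}

$\bullet$ If $K>L_N$, we need to keep track of the logarithms. Let $M$ be the minimum of $c_0N$ and of the least dyadic integer larger than $16\sqrt{NK}$. Then $M^2\sim NK$. By the last line of \eqref{rules},
\[
\alpha_K:=\sum_{M<J\le c_0N}\Delta_Kd_JB=\cO_M^2 .
\]
It remains to decompose
\[
\Delta_K\p_tB(S_Mu)=2\re\Delta_K\big(B_+(S_Mu)\,(i\p_x^2+\cL)S_Mu\big).
\]
We set
\begin{align*}
\beta_K^\sharp&=2\re\Delta_K\big(iB_+(S_{cK}u)\,\p_x^2S_Mu\big),\\
\beta_K&=2\re\Delta_K\Big(B_+(S_Mu)\,\cL S_Mu+i\sum_{cK<J\le M}(d_JB_+)\,\p_x^2S_{CJ}S_Mu\Big).
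\end{align*}
The operator $S_{CJ}$ could be inserted because of the projection $\Delta_K$. We get $\beta_K=M\cO_M+\sum_{J\le M}J^2\cO_J^2=M^2\cO_M^2$. Therefore
\begin{equation}\label{m2}
\mathfrak m_K\lesssim M^{\frac32-s}\ell_N^{\frac12}X\sim(NK)^{0.55}\ell_N^{\frac12}X .
\end{equation}

Let $\zeta_N^\sharp=\frac12\sum_K\p_x^{-1}\beta_K^\sharp$. Only the $u_J$ with $J\sim K$ enter the last factor of $\beta_K^\sharp$. Hence $\zeta_N^\sharp=N\cO_N$, and $\zeta_N^\sharp u_N$ has the required form.

We turn to \eqref{keyest}. Set $G_K=\wt\Delta_K\p_x^{-1}(v'_N\ov{\delta v_N})$. In \eqref{cont}, the expression in parentheses equals $2\p_xf_1\,\ov{f_2}-\p_x(f_1\ov{f_2})$. For $f_1=v_N'$ and $f_2=\delta v_N$, the last two terms of \eqref{cont} have $L^2$ norm $\lesssim N^{-s}\ell_N^CX$, by Corollary \ref{close}. So \eqref{B1} gives
\[
\|G_K\|_2+\frac1{NK}\|\p_tG_K\|_2\lesssim\mathfrak g_K:=K^{-1}(K+L_N)^{\frac12}N^{-1-s}\ell_N^{\frac12}X .
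\]
We also have $\|G_K(T)\|_{L^2}\lesssim K^{-1}\eps_NN^{-s}E$. An integration by parts in time yields
\[
\Big|\int_0^T\!\!\int_\T(\p_t\delta\alpha_K+\delta\beta_K)\,G_K\Big|\lesssim\mathfrak m_K\,\mathfrak g_K+K^{-1}\eps_NN^{-s}\ell_N^CE^2 .
\]
The boundary terms add up to $\lesssim N^{-2s-1/20}E^2$. For $K\le L_N$, \eqref{m1} gives
\[
\mathfrak m_K\,\mathfrak g_K\lesssim\big(K^{-0.2}N^{-0.84}+K^{0.6}N^{-1.14}\big)\ell_N^CX^2,
\]
and the sum over these $K$ is $\lesssim N^{-0.82}X^2$. For $L_N<K\le N$, \eqref{m2} gives
\[
\mathfrak m_K\,\mathfrak g_K\lesssim(K/N)^{0.05}N^{-0.8}\ell_NX^2 .
\]
Since $2s=0.8$, summing over $K$ proves \eqref{keyest}.
\end{proof}

\section{Uniqueness}\label{S5}

\begin{proof}[Proof of Theorem \ref{thm} (i)]
Let $N$ be large. By Propositions \ref{normal} and \ref{key}, we can write
\[
R_N-i\zeta_N^\sharp u_N=\cL a_N+r_N
\]
with the bounds of Proposition \ref{normal}. Set $y_N=v_N-e^{-i\theta_N}a_N$. Since $Na_N$ is negligible, \eqref{conj} and Corollary \ref{close} show that $\cL(e^{-i\theta_N}a_N)-e^{-i\theta_N}\cL a_N$ is negligible. So \eqref{eqv} becomes
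\[
\cL y_N=-i\zeta_Nv_N+\wt r_N,
\]
with $\wt r_N$ negligible. As $\delta y_N(0)=0$,
\[
\|\delta y_N(T)\|_{L^2}^2=2\re\int_0^T\!\!\int_\T\big(-i\,\delta(\zeta_Nv_N)+\delta\wt r_N\big)\ov{\delta y_N}.
\]
We have
\[
\|\delta y_N-\delta v_N\|_2\lesssim N^{-1-s}\ell_NX,\qquad\|\delta(\zeta_Nv_N)\|_2\lesssim N^{\frac12-s}\ell_N^CX .
\]
Up to an error $\lesssim N^{-2s}\ell_NX^2$, we may therefore drop $\delta\wt r_N$ and replace $\delta y_N$ by $\delta v_N$ in the integral. Now
\[
\delta(\zeta_Nv_N)=\zeta_N\,\delta v_N+\delta\zeta_N\,v'_N .
\]
The first term does not contribute, because $\zeta_N$ is real. The second one is controlled by \eqref{keyest}. Moreover $w_N=e^{i\theta_N}\delta v_N+\delta(e^{i\theta_N})v'_N$, so that
\[
N^s\|w_N(T)\|_{L^2}\le N^s\|\delta y_N(T)\|_{L^2}+CN^{-\frac1{20}}E .
\]
Hence there exists $N_1$, depending only on $\Lambda$ and on the equation, such that for $N\ge N_1$,
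\begin{equation}\label{final}
N^{2s}\|w_N(T)\|_{L^2}^2\le C\ell_NX^2+\tfrac12E^2 .
\end{equation}
This also holds for $N<N_1$, by \eqref{mod} and $\|w_N(T)\|_{L^2}^2\le2\|\cL w_N\|_2\|w_N\|_2$.

Let $N_0\ge1$. We use \eqref{final} for $N\le N_0$, and the bound $\|w_N(T)\|_{L^2}\lesssim\eps_N$ for $N>N_0$. We now regard $E$ as a bounded function of $T$. Since $X^2\le\int_0^TE(t)^2\dd t$, we obtain
\[
E(T)^2\le C_1\log(2+N_0)\int_0^TE(t)^2\,\dd t+C_1N_0^{-\frac1{10}},
\]
with $C_1$ independent of $T$ and $N_0$. By Gronwall's lemma,
\[
E(T)^2\le C_1N_0^{-\frac1{10}}(2+N_0)^{C_1T}.
\]
Letting $N_0\to\infty$, we get $w(T)=0$ for $T<1/(10C_1)$. We iterate this to cover any compact interval to the right of $0$. For negative times we consider $\ov u(-t)$, which solves an equation of the same form.
\end{proof}

\section{Construction of the flow and invariance of $\rho$}\label{S6}

\subsection{Integrability of the density}

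\begin{prop}\label{integ}
Let $d=\max(1,\deg A)$. If $V(z)\ge c|z|^q-C$ with $c>0$ and $q>2d$, then $e^{-\cV}\in L^p(\dd\mu)$ for all $p<\infty$.
\end{prop}

\begin{proof}
We use the dual form \cite{BoG} of Talagrand's inequality \cite{Tal}: if $\gamma$ is the standard Gaussian measure on $\R^m$ and $f$ is continuous, then
\[
\log\int e^f\dd\gamma\le\int\sup_{h\in\R^m}\big(f(x+h)-\tfrac12|h|^2\big)\dd\gamma(x).
\]
Since $S_N$ is a contraction of $H^1$, this gives, with $U=S_Nu$,
\begin{equation}\label{var}
\log\int e^{-p\cV(S_Nu)}\dd\mu\le\int\sup_{h\in H^1}\big(-p\cV(U+h)-\|h\|_{H^1}^2\big)\dd\mu(u).
\end{equation}
The integral of $V(U+h)-|U+h|^2$ is at least $c\|h\|_{L^q}^q-C[u]^C$. Next, we expand $\int_\T\ov{A(U+h)}\,\p_xU$ in terms $\int_\T h^j\ov h{}^{\,k}F(U)\p_xU$ with $j+k\le d$. By \eqref{prod1}, each of them is bounded by $C[u]^C\|h^j\ov h{}^{\,k}\|_{W^{1,1}}$. We estimate the term containing $\p_xh$ by the Cauchy--Schwarz inequality, and obtain
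\[
\Big|\int_\T\ov{A(U+h)}\,\p_x(U+h)\Big|\le C[u]^C(1+\|h\|_{L^q})^d(1+\|h\|_{H^1}).
\]
As $\frac dq+\frac12<1$, Young's inequality shows that the supremum in \eqref{var} is at most $C[u]^C$. We conclude with Lemma \ref{gauss} and Fatou's lemma.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm}}

For $R\ge1$, let $\Gamma$ be a smooth bounded function such that $|\Gamma'|\le1$ and $\Gamma(y)=y$ for $|y|\le R$. Set $\mathcal N(u)=B(u)\p_xu-iW(u)+iu$, and consider
\begin{equation}\label{trunc}
\p_tu=i(\p_x^2-1)u+\Gamma'\big(\cV(S_Nu)\big)\,S_N\mathcal N(S_Nu).
\end{equation}
By Proposition \ref{app} below, this equation has a global flow $\Phi_N(t)$, which conserves $P$ and preserves the measure $\dd\rho_N=e^{-\Gamma(\cV(S_Nu))}\dd\mu$. The density of $\rho_N$ is bounded above and below uniformly in $N$. By \eqref{prod1}, Lemma \ref{lyap} applies to \eqref{trunc}, uniformly in $N$, and also to \eqref{eq}. The invariance of $\rho_N$ then gives
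\begin{equation}\label{tight}
\sup_N\int\sup_{|t|\le T}[\Phi_N(t)u_0]\,\dd\mu(u_0)\le C_{R,T}.
\end{equation}

\begin{lemm}\label{limit}
Assume that $\sup_{|t|\le T}[\Phi_N(t)u_0]$ is bounded along a sequence $N\to\infty$, and that $|\cV(u_0)|<R$. Then a subsequence of $\Phi_N(\cdot)u_0$ converges in $C([-T,T]\times\T)$. The limit $u$ is a solution of \eqref{eq} on the connected component of $0$ in the relatively open set $\{|t|\le T:|\cV(u(t))|<R\}$.
\end{lemm}

\begin{proof}
These functions take their values in a compact set $\cE_\Lambda$, and their Fourier coefficients are equicontinuous in time. So Ascoli's theorem applies. By Lemma \ref{product}, $\cV(S_N\cdot)$ and $S_N\mathcal N(S_N\cdot)$ converge uniformly on $\cE_\Lambda$, and $\cV$, $P$, $\mathcal N$ are continuous there. Hence $P(u(t))$ is constant and $\p_tu=i(\p_x^2-1)u+\Gamma'(\cV(u))\mathcal N(u)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm} (ii)]
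By \eqref{tight} and Fatou's lemma, almost every $u_0$ satisfies the assumption of Lemma \ref{limit} for all integers $T$ and $R>|\cV(u_0)|$. For such $u_0$ there is a solution near $t=0$.

Suppose that $t_*=\sup I(u_0)$ is finite and that $|\cV(\Phi(t)u_0)|\le R-1$ on $[0,t_*[$. Take $T>t_*$. By (i) and continuity, the limit given by Lemma \ref{limit} coincides with $\Phi(t)u_0$ on $[0,t_*[$. It is then a solution beyond $t_*$, which is a contradiction. So $\cV(\Phi(t)u_0)$ is unbounded near $t_*$, and in particular $t_*\notin I(u_0)$. The left endpoint is treated in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm} (iii)]
Let $D_t^\Lambda$ be the set of data whose solution exists and stays in $\cE_\Lambda$ between the times $0$ and $t$. The compactness argument of Lemma \ref{limit} and (i) show that $D_t^\Lambda$ is compact, and that $\Phi(t)$ is a homeomorphism from $D_t^\Lambda$ onto $D_{-t}^\Lambda$. Since $D_t$ is the increasing union of the $D_t^\Lambda$, it is enough by inner regularity to treat a compact set $\cK\subset D_t^\Lambda$.

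Choose $R>\sup_{\cE_\Lambda}|\cV|$ and $T=|t|$. Let $u_0\in\cK$. By Lemma \ref{limit} and (i), $\Phi_N(t)u_0$ tends to $\Phi(t)u_0$ along every sequence on which $\sup_{|\tau|\le T}[\Phi_N(\tau)u_0]$ is bounded. In view of \eqref{tight}, this implies that $\Phi_N(t)\to\Phi(t)$ in $\mu$ measure on $\cK$. So for every bounded continuous function $\varphi\ge0$ on $L^2(\T)$,
\[
\int_\cK\varphi\circ\Phi(t)\,\dd\rho=\lim_{N\to\infty}\int_\cK\varphi\circ\Phi_N(t)\,\dd\rho_N\le\lim_{N\to\infty}\int\varphi\,\dd\rho_N=\int\varphi\,e^{-\Gamma(\cV)}\dd\mu .
\]
Let $\varphi$ decrease to the indicator function of the compact set $\Phi(t)\cK\subset\cE_\Lambda$. We get $\rho(\cK)\le\rho(\Phi(t)\cK)$. The same inequality for $\Phi(-t)$ gives equality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm} (iv)]
Use Lemma \ref{lyap} with $r$ the conjugate exponent of $p$, so that $\Xi,\Xi'\in L^1(\dd\rho)$. By (iii),
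\begin{align*}
\int\sup_{t\in I(u_0),\,|t|\le T}\Xi(\Phi(t)u_0)\,\dd\rho(u_0)
&\le\int\Xi\,\dd\rho+\int_{-T}^T\int_{D_t}\Xi'\circ\Phi(t)\,\dd\rho\,\dd t\\
&\le C(1+T).
\end{align*}
Take $T=2^j$ and apply the Borel--Cantelli lemma. For almost every $u_0$ we get $\Xi(\Phi(t)u_0)\le C_{u_0}(1+|t|)^2$ on $I(u_0)$, and hence $[\Phi(t)u_0]\le C_{u_0}\log(2+|t|)$. Since $\cV$ is bounded on each $\cE_\Lambda$, (ii) shows that $I(u_0)=\R$. The last assertion is Proposition \ref{integ}.
\end{proof}

If $H$ is invariant under phase rotations, then the flows $\Phi_N$ conserve the $L^2$ norm, and so does $\Phi$ almost surely. The last proof can then be carried out on a ball of $L^2$, as stated in Remark \ref{rem}.

\appendix
\section{Appendix}

\subsection{Hamiltonian structure of \eqref{eq}}

Since $\re(\ov A\,\p_xu)=\frac12(\ov A\,\p_xu+A\,\p_x\ov u)$, an integration by parts gives the variational derivative
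\[
\frac{\delta\cV}{\delta\ov u}=\frac12\big(\ov{\p_zA(u)}-\p_zA(u)\big)\p_xu+W(u)-u=iB(u)\p_xu+W(u)-u=i\mathcal N(u).
\]
Thus \eqref{eq} reads $i\p_tu=\delta H/\delta\ov u$. The momentum generates the translations, which leave $H$ invariant. It is therefore conserved by smooth solutions.

\subsection{Invariance of $\rho_N$ under the truncated flow}

\begin{prop}\label{app}
Equation \eqref{trunc} defines a global flow on $L^2(\T)$ which preserves $\rho_N$. It conserves $P(S_Ju)$ for every $J\ge2N$, and hence $P$.
\end{prop}

\begin{proof}
The coefficients $c_n=\wh u(n)$, $|n|\le2N$, solve the system $i\dot c_n=\p H_N/\p\ov{c_n}$, where
\[
H_N=\sum_{|n|\le2N}(1+n^2)|c_n|^2+\Gamma\big(\cV(S_Nu)\big).
\]
As $\Gamma$ is bounded, $H_N$ is proper, so the flow is global. By Liouville's theorem it preserves the measure $e^{-H_N}\prod\dd\re c_n\,\dd\im c_n$. By translation invariance it conserves $\sum_{|n|\le2N}n|c_n|^2$. Each of the other coefficients is multiplied by $e^{-i(1+n^2)t}$, which preserves its modulus and its Gaussian law.
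\end{proof}

\end{document}
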